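\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\hA}{\widehat A}
\newcommand{\oA}{\overline A}

\title{Recovering Frobenius modules from their minimal slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kedlaya's minimal slope conjecture, proved by Tsuzuki for curves and by D'Addezio for smooth
varieties over perfect fields, says that an irreducible overconvergent $F$-isocrystal is determined
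by the first step of its slope filtration. We prove it for Frobenius modules without connection,
and with overconvergence relaxed to an arbitrary convex growth condition. We obtain the conjecture
for geometrically unibranch varieties over arbitrary fields, which is the exact class of admissible
singularities, and for regular $F$-finite schemes. We also construct the inverse correspondence and
give a formula for the rank, which answers a question of Tsuzuki.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the minimal slope conjecture is a property of the Frobenius structure alone,
and makes it constructive. We begin with the conjecture and what is known about it.

\subsection{Slope filtrations}
The following notation is used throughout:
\begin{itemize}
\item $k$ : a field of characteristic $p>0$, not necessarily perfect;
\item $R$ : a complete discrete valuation ring of mixed characteristic with residue field $k$,
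uniformizer $\pi$ and field of fractions $K$;
\item $\sigma$ : an endomorphism of $R$ lifting the $q$-th power map, where $q>1$ is a power of $p$.
\end{itemize}
The convergent $F$-isocrystal underlying an overconvergent one $\cM^\dagger$ is written $\cM$.
A slope filtration of $\cM$ is an increasing filtration with isoclinic graded pieces of strictly
increasing slopes. We denote its last proper step by $\cM^1$ and call $\cM/\cM^1$ the maximal slope
quotient. Duality exchanges this quotient with the step of minimal slope. As in \cite{Ts23},
we state everything for the quotient.

\subsection{The minimal slope conjecture}
Kedlaya \cite[Remark 5.14]{Ke22} raised the following problem for smooth connected varieties $X$
over a perfect field. We give the strong dual form of \cite[Conjecture 1.2]{Ts23}, with the slope
filtrations required only on an open subscheme.

\begin{conjecture}\label{conj}
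Let $\cM^\dagger$, $\cN^\dagger$ be irreducible overconvergent $F$-isocrystals on $X/K$, and let $U$
be a dense open subscheme on which $\cM$ and $\cN$ have slope filtrations. Then every nonzero morphism
$h:\cN/\cN^1\to\cM/\cM^1$ on $U$ is induced by a unique morphism
$g^\dagger:\cN^\dagger\to\cM^\dagger$, and $g^\dagger$ is an isomorphism.
\end{conjecture}

Ambrosi and D'Addezio \cite{AD22} treated the case of a finite field when one object has rank one.
Tsuzuki \cite[Theorems 1.3, 1.4]{Ts23} proved the conjecture for curves over perfect fields. Over
finite fields he also obtained an isomorphism in every dimension, with $\overline{\mathbb Q}_p$-coefficients.
D'Addezio \cite{DA23} then settled the case of all smooth varieties over perfect fields, together
with Crew's parabolicity conjecture, by means of a new Lefschetz theorem. For local analogues in one
variable see \cite[Section 4]{Ts23} and \cite{Bh26}.

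The global proofs depend on the connection, for instance through the full faithfulness of
$\cM^\dagger\mapsto\cM$, which is false for Frobenius modules \cite[Remark 2.2.7]{Ts96}. They also
compare two given objects and do not produce $\cM^\dagger$ from $\cM/\cM^1$. Tsuzuki
\cite[Section 1.4]{Ts23} asked how $\cM^\dagger$, or even its rank, can be recovered directly, and
which unit-root objects occur.

\subsection{Results and strategies}
Let $A$ be an \'etale $R[t_1,\dots,t_d]$-algebra such that $A$ and $\oA=A/\pi A$ are domains. Let
$\varphi$ be any lift of Frobenius, compatible with $\sigma$, to the weak completion
$A^\dagger\subset\hA$. Fix generators of the $R$-algebra $A$, and let $A_b$ be the span of the
monomials of degree $\le b$. For a convex function $\gamma\ge0$ with $\gamma(0)=0<\gamma(1)$ put
$$
 A^\gamma=\Bigl\{\sum_{n\ge0}\pi^na_n \Bigm| \text{for some $C$, }
 a_n\in A_{C\gamma(n+C)}\text{ for all $n$}\Bigr\},\qquad B=A^\gamma[1/p].
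$$
For $\gamma(n)=n$ we get $A^\dagger$, and $\varphi$-modules over $B$ are overconvergent
$\sigma$-modules in the sense of Dwork and Wan. For $\gamma(n)=p^{rn}-1$ we get the condition of
$r$-logarithmic decay (\textit{cf.} \cite{KM21}). Let $E$ be the $\pi$-adic completion of the
field of fractions of $A$, and put $M_E=E\otimes_BM$.

\begin{theorem}[Theorem \ref{local}]\label{A}
Let $M$, $N$ be irreducible $\varphi$-modules over $B$. Then every nonzero morphism
$h:N_E/N_E^1\to M_E/M_E^1$ is induced by a unique morphism $N\to M$, which is an isomorphism.
The same holds for $\varphi$-$\nabla$-modules.
\end{theorem}

We prove this for a wider class of rings, which need not be of finite type over $R$. Parabolicity
holds in the same generality (Corollary \ref{parab}). For $F$-isocrystals we obtain the following.

\begin{theorem}[Corollary \ref{global}, Proposition \ref{sharp}]\label{B}
\begin{enumerate}
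\item Conjecture \ref{conj} holds for every connected, geometrically unibranch, separated scheme of
finite type over an arbitrary field $k$.
\item Its analogue for crystalline $F$-isocrystals holds on every connected regular $F$-finite
noetherian $\mathbb F_p$-scheme, such as $\mathrm{Spec}\,\overline{\mathbb F}_p[[t_1,\dots,t_d]]$.
\item Let $k$ be algebraically closed, $R=W(k)$ and $q=p$. If $X$ is of finite type over $k$ and not
geometrically unibranch, then Conjecture \ref{conj} fails on some connected affine \'etale $X$-scheme.
\end{enumerate}
\end{theorem}

For perfect $k$, part (1) can also be obtained by combining \cite{DA23} with a recent result of
Langer and Zhang \cite{LZ26}, whose descent argument we use.

To state the last result, let $L$ be a unit-root convergent $F$-isocrystal on $\mathrm{Spec}\,\oA$,
viewed as a module over $\hA[1/p]$ with a Frobenius $\Phi$ and derivations $\partial_1,\dots,\partial_d$.
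Suppose that it has a basis $\ell=(\ell_1,\dots,\ell_s)$ with $\Phi(\ell)=\ell V$ and
$V\in\mathrm{GL}_s(\hA)$. This holds Zariski locally if $L$ comes from a $p$-adic representation.
Put $L^\circ=\sum\hA\ell_i$. Dwork's operator $\Psi$ (Section \ref{phimod}) is a left inverse of $\Phi$.
Let $L^\sharp\subset L$ be the set of limits
$$
 \lim_{j\to\infty}\Psi^j(\ell u_j),\qquad
 \text{where } u_j\in (A_{Cq^j})^s \text{ for some $C$, and } u_{j+1}-V\varphi(u_j)\to0 .
$$
Such sequences are obtained by alternately applying Frobenius and truncating. Let $D(L)$ be the
smallest $A^\dagger[1/p]$-submodule of $L$ which contains $L^\sharp$ and is stable under $\Phi$ and
the $\partial_i$. We call $L$ \emph{geometric} if it is a quotient of $\cM$, with kernel of negative
generic slopes, for some overconvergent $F$-isocrystal $\cM^\dagger$. We then say that $L$ is the
maximal slope quotient of $\cM^\dagger$.

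\begin{theorem}[Section \ref{recover}]\label{C}
\begin{enumerate}
\item $L$ is geometric if and only if $D(L)$ is finitely generated. In that case $D(L)$ is an
overconvergent $F$-isocrystal with maximal slope quotient $L$, and it is a subquotient of any other.
\item If $\cM^\dagger$ is irreducible with maximal slope quotient $L$, then $\cM^\dagger\cong D(L)$.
\item In the situation of (2), take any nonzero $v\in L^\sharp$. Let $\Sigma_j$ be the set of images
of $v$ under the words of length $\le j$ in $\Phi,\partial_1,\dots,\partial_d$. Let $\chi(b)$ be the
dimension over $k$ of the image of $A_b$ in $\oA$. Then
$$
 \mathrm{rank}\,\cM^\dagger=\max_j\ \lim_{n\to\infty}
 \frac{\mathrm{length}_R\bigl((A_{n^2}\Sigma_j+\pi^nL^\circ)/\pi^nL^\circ\bigr)}{n\,\chi(n^2)} .
$$
\end{enumerate}
\end{theorem}

These results rest on one descent statement, Theorem \ref{key}. For overconvergent $F$-isocrystals
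over a perfect field it is a form of \cite[Proposition 6.1]{Ts23} and of the theorem on
$\dagger$-hulls \cite[Theorem 4.1.3]{DA23}. Over the bounded Robba ring it goes back to de Jong's
opposite slope filtration \cite{dJ98}. Our proof works directly in every dimension. After normalizing
the maximal slope to $0$, we build approximate Frobenius orbits in the maximal slope quotient whose
degrees grow like $q^j$, lift them, and apply $\Psi^j$. This divides degrees by $q^j$ and, in the limit,
kills the lower slopes.

That $\Psi$ improves convergence is a classical idea of Dwork (see \cite{Mo71}), familiar also from
the overconvergence of $\Psi$-fixed vectors in \cite{CC99}. Our approximate orbits take the place of
de Jong's overconvergent vectors over the perfection.

\subsection{Further problems}
The criterion of Theorem \ref{C} (1) is a finiteness condition. We do not express it in terms of
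ramification or $L$-functions, and we do not obtain the list of rank one geometric objects on
$\mathbb G_m$ asked for in \cite{Ts23}. We also leave open whether $F$-finiteness can be weakened to
excellence in Theorem \ref{B} (2).

\subsection{Structure of this paper}
Section \ref{rings} sets up the rings and the Dwork operators. Section \ref{descent} contains the
descent theorem. Theorems \ref{A}, \ref{B} and \ref{C} are deduced from it in Sections \ref{chart},
\ref{schemes} and \ref{recover}, respectively.

\section{Growth conditions and Dwork operators}\label{rings}

This section estimates the effect of Frobenius, and of its left inverse, on degrees.

\subsection{Settings}
We work with the following data:
\begin{itemize}
\item $S$ : a noetherian $\pi$-adically complete $R$-algebra;
\item $A=S[x_1,\dots,x_l]\supset S$ : a finitely generated algebra which is $R$-flat and $\pi$-adically
separated, such that $\oA=A/\pi A$ is a domain;
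\item $A_b$ : the $S$-span of the monomials in the $x_i$ of degree $\le b$, for a real number $b\ge0$;
\item $\hA$, $\hA_f$, $\cO$ : the $\pi$-adic completions of $A$, of $A[1/f]$ for $f\in A\setminus\pi A$,
and of $A_{(\pi)}$;
\item $E=\cO[1/p]$;
\item $d_n(x)$ : the least integer $b\ge0$ with $x\in A_b+\pi^n\cO$, or $\infty$ if there is none,
for $x\in\cO$ and $n\ge1$.
\end{itemize}
The ring $\cO$ is a complete discrete valuation ring, and $\hA_f$ is a closed subring with
$\hA_f\cap\pi\cO=\pi\hA_f$. We have $d_n(x+y)\le\max(d_n(x),d_n(y))$ and $d_n(xy)\le d_n(x)+d_n(y)$.

Fix a convex function $\gamma:\mathbb R_{\ge0}\to\mathbb R_{\ge0}$ with $\gamma(0)=0<\gamma(1)$. It is
nondecreasing and $\gamma(n)\ge n\gamma(1)$. The symbol $G(n)$ stands for a function $C\gamma(n+C)$,
where $C$ may change from one occurrence to the next. Let $A^\gamma\subset\hA$ be the ring of those $x$
which satisfy a bound $d_n(x)\le G(n)$, and put $B=A^\gamma[1/p]$. For $\gamma(n)=n$ we write $A^\dagger$.

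\begin{lemma}\label{div}
\begin{enumerate}
\item There is a constant $c$ with $A_b\cap\pi\cO\subset\pi A_{b+c}$ for all $b$. Hence
$d_n(x)\le d_{n+j}(\pi^jx)+cj$ for $x\in\cO$, and $B\cap\cO=A^\gamma$.
\item $A^\gamma$ consists of the sums $\sum_{j\ge0}\pi^ja_j$ with $a_j\in A_{G(j)}$.
\item Every element of $1+\pi A^\gamma$ is a unit of $A^\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Rees algebra $\bigoplus_{b\in\mathbb N}A_bT^b$ is noetherian, so the $T$-power torsion of its
reduction modulo $\pi$ is killed by some $T^c$. If $a\in A_b\cap\pi\cO=A_b\cap\pi A$, then $aT^b$ is
such a torsion element. Thus $a\in\pi A_{b+c}$.

(2) Such sums lie in $A^\gamma$. Conversely, choose $y_n\in A_{d_n(x)}$ congruent to $x$ modulo $\pi^n$.
By (1), $y_{j+1}-y_j\in\pi^jA_{d_{j+1}(x)+cj}$.

(3) Let $y=\sum_{j\ge1}\pi^ja_j$ with $a_j\in A_{C\gamma(j+C)}$. The function $\gamma(j+C)-\gamma(C)$ is
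superadditive by convexity. So a product $a_{j_1}\cdots a_{j_m}$ with $j_1+\dots+j_m=j$ has degree at
most $C\gamma(j+C)+Cj\gamma(C)$. Therefore $\sum_m y^m\in A^\gamma$.
\end{proof}

\subsection{Charts}

\begin{definition}
A chart is a pair $(A,\varphi)$, with $A$ as above, such that:
\begin{enumerate}
\item[(C1)] $\varphi$ is an endomorphism of $\hA$ which extends $\sigma$, lifts the $q$-th power map,
preserves $S$, and sends each $x_i$ into $A^\dagger$;
\item[(C2)] there are a constant $c_0$ and a family $(e_i)_{i\in I}$ in $A_{c_0}$, with $e_0=1$, whose
reduction is a basis of $\oA$ over $\oA^q$, such that every $a\in A_b$ is congruent modulo $\pi$ to a
finite sum $\sum e_iz_i^q$ with $z_i\in A_{b/q+c_0}$.
\end{enumerate}
\end{definition}

The set $I$ may be infinite. By Kunz's theorem $\oA$ is regular, and in particular normal. The map
$\varphi$ extends to $\hA_f$ and to $E$.

\begin{example}\label{ex}
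Condition (C2) holds in the following two cases.
\begin{enumerate}
\item[(a)] $S=R$ and $A$ is \'etale over $R[t_1,\dots,t_d]$. Take for the $e_i$ the products
$\epsilon t^\alpha$, where $\epsilon$ runs over lifts of a basis of $k$ over $k^q$ and $0\le\alpha_i<q$.
\item[(b)] $S/\pi S$ is $F$-finite and $\oA$ has a finite $p$-basis. Take for the $e_i$ the monomials
with exponents $<q$ in a lift of the $p$-basis.
\end{enumerate}
\end{example}

Indeed, a monomial of degree $\le b$ is $x^\alpha(x^\beta)^q$ with all $\alpha_i<q$ and $|\beta|\le b/q$.
So it suffices to bound the degrees of the coordinates of $sx^\alpha$ modulo $\pi$, uniformly in $s\in S$.
In (a) these are $k$-linear combinations of the coordinates of $x^\alpha$. In (b) it is enough to let $s$
run over a finite set of generators of $S/\pi S$ over its subring of $q$-th powers.

From now on $(A,\varphi)$ is a chart. By successive approximation, every $x\in E$ has a unique expansion
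$$
 x=\sum_{i\in I}e_i\varphi(\psi_i(x)),\qquad \psi_i(x)\in E,\quad\psi_i(x)\to0 .
$$
The maps $\psi_i$ are additive, preserve $\hA$ and each $\pi^n\cO$, and satisfy
$\psi_i(\varphi(y)x)=y\psi_i(x)$. The map $\psi=\psi_0$ is a left inverse of $\varphi$.

\begin{lemma}\label{contr}
After enlarging $c$, we have for all $x\in\hA$, $n\ge1$ and $i\in I$
$$
 d_n(\varphi(x))\le q\,d_n(x)+cn,\qquad d_n(\psi_i(x))\le d_n(x)/q+cn .
$$
In particular $\varphi$ and all the $\psi_i$ preserve $A^\gamma$ and $B$.
\end{lemma}

\begin{proof}
It suffices to treat $x=a\in A_b$. Put $T_b=\{\sum_{j\ge0}\pi^ja_j\mid a_j\in A_{b+c_1j}\}$, so that
$T_bT_{b'}\subset T_{b+b'}$. For large $c_1$ we have $\varphi(x_i)\in T_q$, because
$\varphi(x_i)\in x_i^q+\pi A^\dagger$. Thus $\varphi(A_b)\subset T_{qb}$, which gives the first inequality.

Choose the $z_i$ as in (C2). Then $a-\sum e_i\varphi(z_i)$ lies in $T_{b+(q+1)c_0}$ and is divisible by
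$\pi$. By Lemma \ref{div} (1) there is a constant $c_2$, independent of $a$ and $b$, such that
$$
 a=\sum_ie_i\varphi(z_i)+\sum_{j\ge1}\sigma(\pi)^ja_j,\qquad a_j\in A_{b+c_2j}.
$$
Hence $\psi_i(a)=z_i+\sum_{j\ge1}\pi^j\psi_i(a_j)$. Induction on $n$ now gives
$d_n(\psi_i(a))\le(b+c_2n)/q+c_0$.
\end{proof}

It follows that $(A,\varphi^m)$ is a chart for $q^m$. For (C2) one uses the products
$e_{i_0}e_{i_1}^q\cdots e_{i_{m-1}}^{q^{m-1}}$.

\subsection{$\varphi$-modules}\label{phimod}
A $\varphi$-module over $B$ or $E$ is a finite projective module $M$ with a $\varphi$-linear map $\Phi$
whose linearization $\varphi^\ast M\to M$ is bijective. Its Dwork operators are defined by
$$
 \Psi_i(x\Phi(w))=\psi_i(x)w,\qquad\Psi=\Psi_0 .
$$
They commute with morphisms and with the inclusion $M\subset M_E$, and they preserve $\varphi$-submodules.
On $M_E$ they are continuous, and we have $\Psi\Phi=\mathrm{id}$ and $w=\sum e_i\Phi(\Psi_iw)$.

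Suppose that the continuous differentials of $\hA$ over $R$ have a basis $dt_1,\dots,dt_d$ with $t_i\in A$,
and that the dual derivations $\partial_i$ preserve $B$. This is so in Example \ref{ex} (a), where
$\partial_i$ raises degrees by a bounded amount, and in (b) when $A=S$ and $R=\mathbb Z_p$. A
$\varphi$-$\nabla$-module is then a $\varphi$-module with an integrable connection for which
$\varphi^\ast M\to M$ is horizontal.

\begin{lemma}\label{abel}
\begin{enumerate}
\item A nonzero ideal $J\subset B$ which is stable under all the $\psi_i$ is equal to $B$.
\item A finitely generated $B$-module $M$ with $\varphi^\ast M\cong M$ is projective. The categories of
$\varphi$-modules and of $\varphi$-$\nabla$-modules over $B$ are abelian.
\item Let $M$ be an object of either category and $H$ a subobject of $M_E$. Then $P=H\cap M$ is a subobject
of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
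(1) The image $\overline J$ of $J\cap A^\gamma$ in $\oA$ is a nonzero ideal, since $B\cap\cO=A^\gamma$.
The congruence $x\equiv\sum e_i\psi_i(x)^q$ shows that $\overline J=\overline J^2$. As $\oA$ is a
noetherian domain, $\overline J=\oA$. So $J$ contains a unit by Lemma \ref{div} (3).

(2) The first nonzero Fitting ideal $J$ of $M$ satisfies $J=\varphi(J)B$. It is therefore stable under the
$\psi_i$, so $J=B$ and $M$ is projective. In particular cokernels of morphisms are projective. Hence images
and kernels are direct summands, and their formation commutes with $\varphi^\ast$.

(3) The module $P$ is stable under $\Phi$, and under the connection if there is one. It is enough to show that
it is a direct summand, and we may assume $P\ne0$. Let $P_E\subset H$ be its $E$-span. The endomorphisms
$\theta$ of $M_E$ with image in $P_E$ which act on $P_E$ by a scalar $\tau(\theta)$ form a $\varphi$-submodule
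$\Theta$ of $\mathrm{End}(M)_E$, and $\tau:\Theta\to E$ is a morphism. So the ideal
$\tau(\Theta\cap\mathrm{End}(M))$ of $B$ is stable under the $\psi_i$. It is nonzero, as one sees by clearing
the denominators of a projector defined over the field of fractions of $B$. By (1) it contains $1$. This gives a
projector of $M$ onto $P$.
\end{proof}

\section{Descent of the maximal slope}\label{descent}

This section is devoted to the following theorem.

\begin{theorem}\label{key}
Let $M$ be a nonzero $\varphi$-module over $B$ and $H$ a $\varphi$-submodule of $M_E$. Then the image of $H$ in
the maximal slope quotient $M_E/M_E^1$ is spanned over $E$ by the image of $H\cap M$.
\end{theorem}

\subsection{Lattices}\label{lattices}
We use the standard theory of slopes over $E$ \cite[Chapter 14]{Ke10}. Every $\varphi$-module over $E$ has a
unique slope filtration, which is compatible with subobjects, quotients, duals and tensor products. It is
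horizontal in the presence of a connection (\textit{cf.} \cite[Section 3.2]{Ts23}).

Replacing $(\varphi,\Phi)$ by $(\varphi^m,p^a\Phi^m)$ does not affect the conclusion of Theorem \ref{key}. So
in this section we assume that the maximal slope is $0$. We write $\rho$ for the projection
$M_E\to M_E/M_E^1$.

The dual of $M_E$ has slopes $\ge0$, and so has a $\Phi$-stable lattice. Hence $M_E$ has an $\cO$-lattice
$\Lambda$ with $\Lambda\subset\cO\Phi(\Lambda)$. We are free to multiply it by a power of $p$. Put
$\Lambda^1=\Lambda\cap M_E^1$. Since $\rho(M_E)$ has slope $0$ and $M_E^1$ has negative slopes,
\begin{equation}\label{lat}
 \cO\Phi(\rho\Lambda)=\rho\Lambda,\qquad\Lambda^1\subset\pi\cO\Phi^m(\Lambda^1)\quad\text{for large }m .
\end{equation}
In particular $\Psi_i\Lambda\subset\Lambda$ for all $i$, and $\Psi^j\to0$ uniformly on $\Lambda^1$.

The next lemma is a variant of Katz's results on slope filtrations and unit-root crystals. The point is that
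one denominator $f$ serves modulo all powers of $\pi$.

\begin{lemma}\label{spread}
Let $L'$ be a $\varphi$-submodule of $\rho(M_E)$ of dimension $s$. There are $f\in A\setminus\pi A$ and a row
$y=(y_1,\dots,y_s)$ in $\hA_f[1/p]\otimes_BM$ such that $\ell=\rho(y)$ is a basis of $L'$ and
$\Phi(\ell)=\ell V$ with $V\in\mathrm{GL}_s(\hA_f)$.
\end{lemma}

\begin{proof}
The field of fractions $Q$ of $B$ is dense in $E$, and any finite subset of $Q\cap\cO$ lies in some $\hA_f$.
Choose a basis $(\omega',\omega'')$ of $\Lambda$ in $Q\otimes M$ with the following properties modulo $\pi$: the
row $\omega''$ is a basis of $\Lambda^1$, and the first $s$ entries of $\nu=\rho(\omega')$ are a basis of
$L'\cap\rho\Lambda$. Then $\nu$ is a basis of $\rho\Lambda$, and $\rho(\omega'')=\nu X$ with $X\equiv0\bmod\pi$.

Write $(\omega',\omega'')=\Phi^m(\omega',\omega'')F$, where $F=(F_{ij})$ is a block matrix over $Q\cap\cO$.
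Applying $\rho$ gives $\nu=\Phi^m(\nu)U$, where
$$
 U=F_{11}+\varphi^m(X)F_{21},\qquad UX=F_{12}+\varphi^m(X)F_{22}.
$$
By \eqref{lat}, $U$ and hence $F_{11}$ are invertible over $\cO$, and for some $m$ the blocks $F_{12}$ and
$F_{22}$ are divisible by $\pi$. Choose $f$ so that the basis lies in $\hA_f[1/p]\otimes M$, and so that $F$ and
$F_{11}^{-1}$ have entries in $\hA_f$, both for this $m$ and for $m=1$. If $X$ has entries in $\hA_f$ modulo
$\pi^n$, the second equation shows that the same is true modulo $\pi^{n+1}$. So $X$ has entries in $\hA_f$.
From now on take $m=1$. Then $U$ is invertible over $\hA_f$.

The lattice $L'\cap\rho\Lambda$ has a basis $\ell=\nu\binom1Y$ with $Y\equiv0\bmod\pi$. Write $U=(U_{ij})$ in the
corresponding blocks. The stability of $L'$ means that $\ell=\Phi(\ell)U'$, where
$$
 U'=U_{11}+U_{12}Y,\qquad\varphi(Y)U'=U_{21}+U_{22}Y .
$$
Thus $U_{21}\equiv0\bmod\pi$, and $U_{11}$ is invertible over $\hA_f$. Suppose that $Y=Y_0+\pi^nZ$ with $n\ge1$,
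where $Y_0$ has entries in $\pi\hA_f$ and $Z$ in $\cO$. The second equation modulo $\pi^{n+1}$ shows that
$$
 \epsilon\,\overline Z^{(q)}\overline U_{11}-\overline U_{22}\overline Z
$$
has entries in $\oA[1/f]$. Here $\epsilon\in k^\times$ is the class of $(\sigma(\pi)/\pi)^n$, and
$\overline Z^{(q)}$ is the matrix of $q$-th powers. So the $q$-th power of each entry of $\overline Z$ is an
affine linear combination of the entries, with coefficients in $\oA[1/f]$. The entries therefore generate a
finite $\oA[1/f]$-algebra, and by normality they lie in $\oA[1/f]$. By induction $Y$ has entries in $\hA_f$.
Take $y=\omega'\binom1Y$ and $V=U'^{-1}$.
\end{proof}

\subsection{Approximate orbits}

\begin{definition}
Let $V\in\mathrm{GL}_s(\hA_f)$. An approximate orbit for $(f,V)$ is a sequence of columns
$u_j\in(f^{a_j}A_{b_j})^s$, $j\ge0$, with nonnegative integers $a_j$, $b_j$, such that
$$
 u_{j+1}-V\varphi(u_j)\to0,\qquad a_j\to\infty,\qquad a_j+b_j=O(q^j).
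$$
\end{definition}

\begin{lemma}\label{orbit}
Let $a$ be a sufficiently large integer and $\epsilon$ a standard basis vector. There is an approximate orbit
with $u_0=f^a\epsilon$ and $u_{j+1}\equiv V\varphi(u_j)\bmod\pi$ for all $j$.
\end{lemma}

\begin{proof}
Choose an integer $\delta$ with $f\in A_{\delta-1}$. We claim that for every $n$ there is an integer $C_n\ge0$
such that, for all integers $a,b\ge0$ and $C\ge C_n$,
\begin{equation}\label{step}
 V\varphi\bigl((f^aA_b)^s\bigr)\subset(f^{qa-C}A_{qb+\delta C}+\pi^n\cO)^s .
\end{equation}
Write $\varphi(f)=f^q+\pi z$ and work modulo $\pi^n$. By the binomial formula, $\varphi(f)^a$ is $f^{qa-qn}$
times an $R$-linear combination of the finitely many elements $f^{q(n-i)}z^i$, $i<n$. The entries of $V$ lie in
$A[1/f]$, and $\varphi(A_b)\subset A_{qb+cn}$. So the left side has entries in $f^{qa-C_n}A_{qb+C_n}$ for some
$C_n$. The claim follows from the choice of $\delta$.

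Put $a_0=a$, $b_0=0$, $a_{j+1}=qa_j-(j+C_1)$ and $b_{j+1}=qb_j+\delta(j+C_1)$. The series
$\sum(j+C_1)q^{-j-1}$ converges. Hence $a_j+b_j=O(q^j)$, and $a_j\ge q^j$ if $a$ is large. Let $n_j$ be the
largest $n\le j+1$ with $C_n\le j+C_1$. Then $n_j\ge1$ and $n_j\to\infty$. By \eqref{step} we can choose
inductively $u_{j+1}\in(f^{a_{j+1}}A_{b_{j+1}})^s$ congruent to $V\varphi(u_j)$ modulo $\pi^{n_j}$.
\end{proof}

\subsection{Contraction}\label{contraction}
Choose finitely many $\mu_\alpha\in M$ and $\lambda_\alpha\in M^\vee$ such that
$w=\sum\lambda_\alpha(w)\mu_\alpha$ for all $w$, scaled so that $\lambda_\alpha(\Lambda)\subset\cO$. Define
$\lambda'_\alpha\in M^\vee$ by $\lambda'_\alpha\circ\Phi=\varphi\circ\lambda_\alpha$. Then
\begin{equation}\label{coord}
 \lambda_\alpha(\Psi_iw)=\psi_i(\lambda'_\alpha(w))\qquad(w\in M_E).
\end{equation}
Fix $\kappa\ge0$ such that $\pi^\kappa\mu_\alpha\in\Lambda$ and $\pi^\kappa\lambda'_\alpha(\mu_\beta)\in A^\gamma$
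for all $\alpha,\beta$. For $w\in\Lambda$ we use two degrees:
$$
 d_n(w)=\max_\alpha d_n(\lambda_\alpha(w)),\qquad
 \Delta_n(w)=\inf\Bigl\{b\Bigm|w\in\sum_\alpha A_b\mu_\alpha+\pi^n\Lambda\Bigr\}.
$$
The second one lets us iterate $\Psi$ without losing $\pi$-adic precision.

\begin{lemma}\label{degrees}
For $w\in\Lambda$ and $j\ge0$ we have, with $G$ independent of $w$ and $j$,
$$
 \Delta_n(w)\le d_{n+\kappa}(w),\qquad d_n(w)\le\Delta_n(w)+G(n),\qquad
 \Delta_n(\Psi^jw)\le q^{-j}\Delta_n(w)+G(n).
$$
\end{lemma}

\begin{proof}
The first inequality follows from $w=\sum\lambda_\alpha(w)\mu_\alpha$. The other two depend only on $w$ modulo
$\pi^n\Lambda$, so we may assume that $w=\sum a_\beta\mu_\beta$ with $a_\beta\in A_b$ and $b=\Delta_n(w)$.

The element $\pi^\kappa\lambda_\alpha(w)$ is a combination, with coefficients $a_\beta$, of the fixed elements
$\pi^\kappa\lambda_\alpha(\mu_\beta)\in A^\gamma$. Together with Lemma \ref{div} (1), this gives the second
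inequality. By \eqref{coord},
$$
 \pi^\kappa\lambda_\alpha(\Psi w)=\psi\Bigl(\sum_\beta a_\beta\,\sigma(\pi)^\kappa\lambda'_\alpha(\mu_\beta)\Bigr).
$$
By Lemma \ref{contr} this element has $d_{n+2\kappa}\le b/q+G(n)$. Dividing by $\pi^\kappa$, we get
$\Delta_n(\Psi w)\le d_{n+\kappa}(\Psi w)\le b/q+G(n)$. The third inequality follows by iteration, since
$\sum_{j\ge0}q^{-j}\le2$.
\end{proof}

\begin{proposition}\label{limit}
Let $y$ be a row of $s$ elements of $\hA_f[1/p]\otimes M$ such that $\ell=\rho(y)$ satisfies $\Phi(\ell)=\ell V$
with $V\in\mathrm{GL}_s(\hA_f)$. Let $(u_j)$ be an approximate orbit for $(f,V)$. Then $\Psi^j(yu_j)$ converges to
an element $v$ of $M$. Moreover, $v$ lies in every $\varphi$-submodule $H\subset M_E$ such that $\rho(H)$ contains
the entries of $\ell$.
\end{proposition}

\begin{proof}
Scale $\Lambda$ so that it contains the entries of $y$, and put $w_j=yu_j\in\Lambda$. The element
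$z_j=\Psi w_{j+1}-w_j$ lies in $\Lambda$, and
$$
 \rho(z_j)=\Psi\bigl(\ell(u_{j+1}-V\varphi(u_j))\bigr)\to0 .
$$
So $z_j\in\pi^{n_j}\Lambda+\Lambda^1$ with $n_j\to\infty$. Hence $\Psi^{j+1}w_{j+1}-\Psi^jw_j=\Psi^jz_j\to0$, and
the limit $v\in\Lambda$ exists.

Write $y=y'+y''$, with $y'$ in $H$ and $y''$ in $M_E^1$. Then $\Psi^j(y'u_j)\in H$ and $\Psi^j(y''u_j)\to0$. Since
$H$ is closed, $v\in H$.

Finally, fix $n$. The elements $\lambda_\alpha(y_i)$ lie in $\hA_f$, and so in $f^{-C}A_C+\pi^{n+\kappa}\cO$ for some
$C$ depending on $n$. Let $f\in A_\delta$. Once $a_j\ge C$, the denominators cancel and
$\Delta_n(w_j)\le d_{n+\kappa}(w_j)\le\delta a_j+b_j+C$. For large $j$ we have
$v\equiv\Psi^jw_j\bmod\pi^n\Lambda$. So Lemma \ref{degrees} gives
$$
 \Delta_n(v)\le\limsup_{j\to\infty}q^{-j}(\delta a_j+b_j)+G(n).
$$
The first term on the right is finite and does not depend on $n$. Thus $d_n(v)\le G(n)$. All the
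$\lambda_\alpha(v)$ therefore lie in $A^\gamma$, and $v\in M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Apply Lemma \ref{spread} to $L'=\rho(H)$, and Lemma \ref{orbit} to the $i$-th standard basis vector.
Proposition \ref{limit} yields $v_i\in H\cap M$, with
$$
 \rho(v_i)=f^a\ell_i+\sum_{j\ge0}\Psi^{j+1}\bigl(\ell(u_{j+1}-V\varphi(u_j))\bigr).
$$
The lattice $\sum\cO\ell_i$ is stable under $\Psi$, because $V$ is invertible. So $\rho(v_i)$ is congruent to
$f^a\ell_i$ modulo $\pi$ times this lattice. Hence the $\rho(v_i)$ form a basis of $L'$.
\end{proof}

\section{The minimal slope conjecture on a chart}\label{chart}

In this section $(A,\varphi)$ is any chart and $\gamma$ is any growth function as above. The word ``object''
means either $\varphi$-module throughout or $\varphi$-$\nabla$-module throughout.

\begin{theorem}\label{local}
Let $M$, $N$ be irreducible objects over $B$, and $h:N_E/N_E^1\to M_E/M_E^1$ a nonzero morphism. Then $h$ is
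induced by a unique morphism $g:N\to M$, and $g$ is an isomorphism.
\end{theorem}

\begin{proof}
Since $h\ne0$, the two maximal slopes agree. The maximal slope quotient of $N_E\oplus M_E$ therefore contains the
graph of $h$. Let $H\subset N_E\oplus M_E$ be the inverse image of this graph. By Lemma \ref{abel} (3) and
Theorem \ref{key}, $P=H\cap(N\oplus M)$ is a nonzero subobject.

The subobject $P\cap M$ of $M$ is contained in $M_E^1$, so it is zero. Hence the projection $P\to N$ is injective,
and so is an isomorphism. Thus $P$ is the graph of a morphism $g$, which induces $h$ because $P\subset H$. Being
nonzero, $g$ is an isomorphism. A morphism which induces $0$ is not an isomorphism, and hence vanishes. This gives
uniqueness.
\end{proof}

A tensor construction on $M$ is a finite direct sum $T$ of objects $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$. Let
$\mathbf G(M)\subset\mathrm{GL}(M_E)$ be the stabilizer of the spaces $P_E$, for all subobjects $P$ of all such $T$.
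Let $\mathbf G(M_E)$ be the stabilizer of all subobjects of all the $T_E$. These are the Tannakian monodromy groups
of $M$ and $M_E$, Frobenius structure included. The following deduction is modelled on \cite[Section 4]{DA23}.

\begin{corollary}\label{parab}
$\mathbf G(M_E)$ is the stabilizer in $\mathbf G(M)$ of the slope filtration of $M_E$.
\end{corollary}

\begin{proof}
One inclusion is clear. Let $\xi\in\mathbf G(M)$ preserve the slope filtration of $M_E$, and hence that of every
tensor construction. Let $H\subset T_E$ be a subobject of codimension $r>0$, and put $T'=T^{\otimes r}$. It suffices
to show that $\xi$ preserves the hyperplane $H'=\mathrm{Ker}(T'_E\to\wedge^r(T_E/H))$.

Put $P=H'\cap T'$ and $N=T'/P$. The hyperplane $H'/P_E$ of $N_E$ meets $N$ in $0$. By Theorem \ref{key} it is
contained in $N_E^1$, and so equals $N_E^1$. Thus $H'$ is the sum of $P_E$ and a step of the slope filtration of
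$T'_E$. Both are preserved by $\xi$.
\end{proof}

\section{In the case of $F$-isocrystals}\label{schemes}

We now globalize Theorem \ref{key}, in two situations.
\begin{enumerate}
\item[(a)] $X$ is connected, geometrically unibranch, separated and of finite type over $k$. The objects are the
overconvergent $F$-isocrystals on $X/K$.
\item[(b)] $X$ is a connected regular $F$-finite noetherian $\mathbb F_p$-scheme. The objects are the coherent
crystals on $X/\mathbb Z_p$ up to isogeny, equipped with an isomorphism from their pull-back by the $q$-Frobenius.
Here the symbol $\dagger$ is to be ignored.
\end{enumerate}
In both cases $X$ is irreducible. Isocrystals on a connected base of either kind have constant rank, and restriction
is exact and preserves ranks. So an inclusion between two subobjects can be tested on any nonempty open subscheme,
and in the convergent category.

\subsection{Descent of subobjects}

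\begin{theorem}\label{gkey}
Let $\cM^\dagger$ be an object on $X$ with maximal generic slope $s$. Let $U$ be a dense open subscheme and $\cH$ a
subobject of $\cM|_U$. Then there is a subobject $\cP^\dagger\subset\cM^\dagger$ such that $\cP|_U\subset\cH$ and $s$
has the same multiplicity among the generic slopes of $\cP$ and of $\cH$.
\end{theorem}

\begin{proof}
\emph{Step 1: case (b), and case (a) with $X$ smooth.} Consider all subobjects of restrictions of $\cH$ to dense open
subschemes in which $s$ has the same multiplicity as in $\cH$. We may assume that $\cH$ has the least rank among them.

Cover $X$ by affine open subschemes $W=\mathrm{Spec}\,\oA$ which come from charts, and take $\gamma(n)=n$.
In case (a) we use Example \ref{ex} (a). Objects on $W$ are then the same as $\varphi$-$\nabla$-modules over $B$
\cite[Corollaire 2.5.8]{Be96}. In case (b), $X$ locally has a finite $p$-basis, and hence a flat $p$-complete lift $S$
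with a Frobenius (\cite[Section 1]{BM90}, \cite[Section 2]{Dr22}). We use Example \ref{ex} (b) with $A=S$. Coherent
crystals on $W$ are finite $S$-modules with an integrable, topologically quasi-nilpotent connection
\cite[Proposition 1.3.3]{BM90}. By Lemma \ref{abel} (2), an object gives a $\varphi$-$\nabla$-module over $B$. Each
$\varphi$-$\nabla$-submodule comes from a subobject, namely from its inverse image in a fixed crystal representing the
object.

Let $M$ be the module of $\cM^\dagger$ on $W$. Choose $f$ with $W_f=\mathrm{Spec}\,\oA[1/f]\subset U$. Then $\cH$ gives
a direct summand of $\hA_f[1/p]\otimes M$, whose $E$-span we call $H$. By Lemma \ref{abel} (3), $H\cap M$ defines a
subobject $\cP_W^\dagger$ on $W$, and $\cP_W\subset\cH$ on $W_f$. By Theorem \ref{key} the multiplicities of $s$ agree.
By minimality, $\cP_W=\cH$ on $W_f$. Hence the $\cP_W^\dagger$ agree on overlaps, and they glue.

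\emph{Step 2: case (a), when $X_{\rm red}$ is generically smooth and has an alteration $Y$ which is smooth over $k$.}
Shrink $U$ so that $U_{\rm red}$ is smooth. Step 1 gives $\cP_U^\dagger\subset\cM^\dagger|_U$, and we must extend it to
$X$. For perfect $k$ this is \cite[Proposition 2.1]{LZ26}. We repeat the argument, which needs perfectness only to find
$Y$.

Overconvergent subisocrystals extend from a dense open subscheme of a smooth variety
\cite[Proposition 5.3.1]{Ke07}. So the pull-back of $\cP_U^\dagger$ extends to a subisocrystal $\cP_Y^\dagger$ on $Y$.
Let $Y\to X'\to X$ be the Stein factorization. The finite map $X'\to X$ is universally open, because $X$ is geometrically
unibranch \cite[Tag 0F32]{St}. Hence every connected component of $X'\times_XX'$, and so of $Y\times_XY$, meets the
inverse image of $U$. The two pull-backs of $\cP_Y^\dagger$ to $Y\times_XY$ agree over $U$, and therefore everywhere.
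Proper surjections are of effective descent for overconvergent isocrystals \cite[Theorem 5.1]{La22}. So $\cP_Y^\dagger$
descends to a subisocrystal of $\cM^\dagger$. It is stable under Frobenius, since this can be tested on $U$.

\emph{Step 3: case (a) in general.} Let $X^{(m)}$ be the base change of $X$ by the $q^m$-th power map of $k$. It is
universally homeomorphic to $X$, and hence connected and geometrically unibranch. By de Jong's theorem \cite{dJ96} over
the perfection of $k$, it satisfies the hypothesis of Step 2 for large $m$. Apply Step 2 to the base changes of
$\cM^\dagger$ and $\cH$ by $\sigma^m$, and pull the result back by the relative Frobenius $X\to X^{(m)}$. This proves the
theorem for the pair $((F^m)^\ast\cM^\dagger,(F^m)^\ast\cH)$, which the Frobenius structure identifies with
$(\cM^\dagger,\cH)$.
\end{proof}

\begin{corollary}\label{global}
Conjecture \ref{conj} holds in the situations (a) and (b).
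\end{corollary}

\begin{proof}
Apply Theorem \ref{gkey} to $\cN^\dagger\oplus\cM^\dagger$ and the inverse image $\cH$ of the graph of $h$. We get
$\cP^\dagger\ne0$ with $\cP|_U\subset\cH$. The rest of the proof of Theorem \ref{local} applies unchanged.
\end{proof}

\subsection{Necessity of the unibranch condition}

\begin{proposition}\label{sharp}
Let $k$ be algebraically closed, $R=W(k)$ and $q=p$. Let $X$ be of finite type over $k$ and not geometrically unibranch.
Then some connected affine \'etale $X$-scheme $X'$ carries two nonisomorphic irreducible overconvergent $F$-isocrystals
which have slope filtrations on $X'$ and isomorphic maximal slope quotients.
\end{proposition}

\begin{proof}
Choose a reducible affine \'etale $X$-scheme $X'$ all of whose irreducible components pass through one closed point $x$.
Let $X_1$ be a component and $X_2$ the union of the others, both reduced. For $i=1,2$ choose a function $f_i$ on $X'$ which
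vanishes on $X_{3-i}$ but not identically on $X_i$.

Let $\mathcal E^\dagger$ be the first relative rigid cohomology of a non-isotrivial family of ordinary elliptic curves over
a neighbourhood of $0$ in $\mathbb A^1_k$. Let $\mathcal K^\dagger$ be the rank one unit-root object attached to a quadratic
character of $k(t)$ which is unramified at $0$. There are infinitely many such characters, and only finitely many become
trivial in a given finitely generated extension of $k(t)$. So we may assume that $f_2^\ast\mathcal K^\dagger$ is nontrivial
at some generic point of $X_2$. Shrink $X'$ around $x$ so that $\cM^\dagger=f_1^\ast\mathcal E^\dagger$ and
$f_2^\ast\mathcal K^\dagger$ are defined.

On $X_2$, the object $\cM^\dagger$ is the constant object $\mathbf 1\oplus\mathbf 1(-1)$, of slopes $0$ and $1$. Define
$\cN^\dagger$ by gluing $\cM^\dagger|_{X_1}$ to $f_2^\ast\mathcal K^\dagger\oplus\mathbf 1(-1)$ on $X_2$, using a
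trivialization of the fibre of $\mathcal K^\dagger$ at $0$. This is possible by descent along $X_1\sqcup X_2\to X'$
\cite[Theorem 5.1]{La22}. By the same descent for convergent isocrystals \cite[Theorem 4.6]{Og84}, $\cN$ has a slope
filtration and $\cN/\cN^1\cong\cM/\cM^1$.

On $X_1$ both objects come from a non-isotrivial family of elliptic curves. They are irreducible, because the unit-root part
of such a family is not overconvergent \cite[Remark 4.15]{Cr87}. They are not isomorphic on $X_2$.
\end{proof}

\section{Recovering the overconvergent $F$-isocrystal}\label{recover}

We prove Theorem \ref{C}, keeping its notation. The chart is that of Example \ref{ex} (a), and $B=A^\dagger[1/p]$. This ring
is noetherian \cite{Fu69}, and a finitely generated module with a connection over $B$ or $\hA[1/p]$ is projective. We
identify overconvergent $F$-isocrystals with $\varphi$-$\nabla$-modules over $B$.

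\subsection{The inverse correspondence}
The sequences which define $L^\sharp$ are the approximate orbits for $(1,V)$. Since $\Psi$ preserves each $\pi^nL^\circ$, the
limits exist. As in the proof of Theorem \ref{key}, Lemma \ref{orbit} gives elements of $L^\sharp$ congruent to
$\ell_1,\dots,\ell_s$ modulo $\pi L^\circ$. So $L^\sharp$ generates $L$ over $\hA[1/p]$.

\begin{proof}[Proof of Theorem \ref{C} (1) and (2)]
Let $M$ have maximal slope quotient $\rho:\hA[1/p]\otimes M\to L$. Lift $\ell$ to a row $y$, and apply Proposition
\ref{limit} with $f=1$. This shows that $L^\sharp\subset\rho(M)$. Hence
\begin{equation}\label{incl}
 D(L)\subset\rho(M),
\end{equation}
and $D(L)$ is finitely generated.

Conversely, suppose that $D=D(L)$ is finitely generated. It is then projective. Let $w_1,\dots,w_r\in D$ be linearly
independent over $B$. A relation $\sum x_j\Phi(w_j)=0$ over $B$ gives $\sum_j\psi_i(x_j)w_j=0$ for every $i$, so that all the
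$x_j$ vanish. Hence the horizontal map $\varphi^\ast D\to D$ is injective with torsion cokernel. The cokernel has a connection,
so it is zero. Thus $D$ is a $\varphi$-$\nabla$-module.

The natural map $\hA[1/p]\otimes D\to L$ is surjective. The kernel $H$ of $D_E\to E\otimes L$ meets $D$ in $0$, so
$H\subset D_E^1$ by Theorem \ref{key}. Since $D_E/H$ is isoclinic, $H=D_E^1$. So $L$ is the maximal slope quotient of $D$. By
\eqref{incl}, $D$ is a subquotient of every $M$ as above. If $M$ is irreducible, then $M\cong\rho(M)$, and its nonzero
subobject $D$ is all of it.
\end{proof}

\subsection{A formula for the rank}
Let $L$ be geometric and $M=D(L)$, so that $\rho$ is injective on $M$. We first make this injectivity quantitative. We use
$\Lambda$ and $d_n$ as in Sections \ref{lattices} and \ref{contraction}. Orders of divisibility by $\pi$ are taken with respect to
$\Lambda$ and $\rho\Lambda$, and are denoted by $\mathrm{ord}$.

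\begin{proposition}\label{liouville}
Fix a sufficiently large integer $C$, and put
$$
 M(b)=\{w\in\Lambda\mid d_n(w)\le b+2Cn\text{ for all }n\ge1\}\subset M .
$$
Let $\nu(b)$ be the least upper bound in $[0,\infty]$ of $\mathrm{ord}\,\rho(w)$ for $w\in M(b)\setminus\pi\Lambda$. Then
$\nu(b)=O(\log b)$ as $b\to\infty$.
\end{proposition}

\begin{proof}
The $R$-module $M(b)$ is closed in $\Lambda$, and its image in each $\Lambda/\pi^n\Lambda$ has finite length. Its closed
submodules $\{w\mid\mathrm{ord}\,\rho(w)\ge m\}$ have zero intersection. Their images in $\Lambda/\pi^n\Lambda$ stabilize as $m$
grows, and the stable images form a surjective system in $n$ whose limit is zero. So these submodules lie in $\pi\Lambda$ for
large $m$. This shows that $\nu(b)$ is finite.

Choose $\kappa'$ with $\pi^{\kappa'}\Phi(\Lambda)\subset\Lambda$, and let $w\in M(b)\setminus\pi\Lambda$. Since
$w=\sum e_i\Phi(\Psi_iw)$, some $\Psi_iw$ has order $j\le\kappa'$. Put $w'=\pi^{-j}\Psi_iw\in\Lambda\setminus\pi\Lambda$. Then
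$\mathrm{ord}\,\rho(w')\ge\mathrm{ord}\,\rho(w)-\kappa'$. By \eqref{coord},
$$
 \pi^{j+\kappa}\lambda_\alpha(w')=\psi_i\Bigl(\sum_\beta\lambda_\beta(w)\,\sigma(\pi)^\kappa\lambda'_\alpha(\mu_\beta)\Bigr).
$$
So Lemmas \ref{div} (1) and \ref{contr} give $d_n(w')\le d_{n+C}(w)/q+Cn$, for every $C$ above a bound which is independent of
$w$, $i$ and $n$. As $q\ge2$, it follows that $w'\in M(b/q+C^2)$. Hence $\nu(b)\le\nu(b/q+C^2)+\kappa'$. After $O(\log b)$
iterations the argument of $\nu$ is at most $2C^2+1$.
\end{proof}

\begin{theorem}\label{rank}
Let $L$ be geometric, and let $\Sigma$ be a finite subset of $D(L)$. Then the rank $r$ of the $B$-module generated by $\Sigma$ is
$$
 r=\lim_{n\to\infty}\frac{\mathrm{length}_R\bigl((A_{n^2}\Sigma+\pi^nL^\circ)/\pi^nL^\circ\bigr)}{n\,\chi(n^2)},
 \qquad\text{where } A_{n^2}\Sigma=\sum_{v\in\Sigma}A_{n^2}v .
$$
\end{theorem}

\begin{proof}
Choose $\Lambda$, and then $C$, so that $\Sigma\subset M(0)$. The lattices $\cO L^\circ$ and $\rho\Lambda$ are commensurable. Suppose
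that $w\in A_{n^2}\Sigma$ has order $j\le n$ and that $\rho(w)\in\pi^nL^\circ$. By Lemma \ref{div} (1),
$\pi^{-j}w\in M(n^2+O(n))$. Proposition \ref{liouville} then gives $j\ge n-O(\log n)$. Conversely,
$\rho(M\cap\pi^{n+O(1)}\Lambda)\subset\pi^nL^\circ$. It therefore suffices to show that, for $m=n+O(\log n)$, the image of
$A_{n^2}\Sigma$ in $\Lambda/\pi^m\Lambda$ has length $(r+o(1))\,n\chi(n^2)$.

By Lemma \ref{div} (1), the length of the image of $A_b$ in $\cO/\pi^m\cO$ lies between $m\chi(b)$ and $m\chi(b+cm)$. Choose $r$
elements of $\Sigma$ which are independent over $B$, and hence independent over $E$ in $M_E$. They give the lower bound
$r(m-O(1))\chi(n^2)$.

Next choose $r$ of the forms $\lambda_\alpha$ which are coordinates on the $E$-span of $\Sigma$ in $M_E$. Modulo $\pi^{m+O(1)}$ they
map $A_{n^2}\Sigma$ into $A_{n^2+O(n)}$. This gives the upper bound $r(m+O(1))\chi(n^2+O(n))$. Since $\chi$ is a polynomial for large
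integer arguments, both bounds are $(r+o(1))\,n\chi(n^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} (3)]
The $E$-span $H$ of $\bigcup_j\Sigma_j$ in $D(L)_E$ is a $\varphi$-$\nabla$-submodule, and $H\cap D(L)$ contains $v$. By Lemma
\ref{abel} (3) and irreducibility, $H=D(L)_E$. So $\Sigma_j$ generates a submodule of full rank for large $j$, and Theorem \ref{rank}
applies.
\end{proof}

\end{document}
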